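\documentclass{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cv}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Transverse Stability of Finite-Gap KdV Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q53; Secondary 35B35, 37K20, 37K45.}
\keywords{KP-I equation, finite-gap solutions, spectral curves, orbital stability}

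\begin{abstract}
Periodic solutions of the KdV equation are solutions of the KP-I equation that do not depend on the transverse variable. We determine when the torus of periodic finite-gap solutions with a given spectral curve, of any genus, is nonlinearly stable under KP-I in the energy norm. Apart from finitely many transverse periods, stability is equivalent to an explicit condition on the Hill discriminant. The condition holds for all short transverse periods and fails for all long ones. When it fails there is a smooth solution homoclinic to the torus. Stability is proved by taking residues, on the spectral curve, of the second variation of conserved Bloch eigenvalues. Instability for long transverse periods extends to every non-constant smooth periodic potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the KP-I equation
\begin{equation}\label{KP}
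u_t-6uu_x+u_{xxx}=3\partial_x^{-1}u_{yy},\qquad \int_0^1u\,dx=0,
\end{equation}
for a real function on the torus $(\br/\bz)\times(\br/L\bz)$. Here $\partial_x^{-1}$ is the primitive with zero mean in $x$. We put $k=2\pi/L$ and write $\langle\cdot\rangle$ for the average over the torus. Smooth solutions conserve the energy
\[
E(u)=\tfrac12\|u\|^2+\langle u^3\rangle,\qquad \|u\|^2=\langle u_x^2+3(\partial_x^{-1}u_y)^2\rangle .
\]
Let $\ce$ be the real Hilbert space of functions with zero mean in $x$ and $\|u\|<\infty$. All distances are taken in $\ce$.

Solutions of \eqref{KP} that are independent of $y$ are solutions of the KdV equation. Let $q(x)$ be real, smooth, $1$-periodic and non-constant, with zero mean. Let $\Delta(\lambda)$ be the discriminant of $H=-\partial_x^2+q$, i.e.\ the trace of its monodromy matrix. The real potentials with the same discriminant form a torus $\ct$, invariant under the KdV flow, whose dimension $g$ is the number of open gaps in the spectrum of $H$. The potential is \emph{finite-gap} if $g<\infty$. For $g=1$ the torus consists of the translates of a cnoidal wave, and for $g\geq2$ it consists of $g$-phase waves.

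\begin{definition}
The torus $\ct$ is \emph{stable} for the period $L$ if for every $\varepsilon>0$ there is $\varepsilon'>0$ such that every smooth solution of \eqref{KP} with $\dist(u(0),\ct)<\varepsilon'$ satisfies $\dist(u(t),\ct)<\varepsilon$ throughout its interval of existence.
\end{definition}

The problem of transverse stability goes back to Kadomtsev and Petviashvili \cite{KP}. For the line soliton of KP-I it is well understood. Zakharov \cite{Zak} exhibited an instability, Rousset and Tzvetkov \cite{RT} found the sharp threshold between nonlinear stability and instability, and Yamazaki \cite{Yam} treated the critical case. For periodic travelling waves there are spectral instability results \cite{KSF,JZ,Har,HSS}. Within the KdV equation itself, finite-gap tori of every genus are stable \cite{McK,ND}.

The Lyapunov function used in \cite{ND} for a $g$-phase wave is built from polynomial integrals whose order grows with $g$. This method does not carry over to KP-I, whose higher formal integrals are not defined on the natural function spaces \cite{MST}. To our knowledge, no nonlinear transverse stability result was known for periodic waves with $g\geq2$. The following theorem gives the criterion in every genus.

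\begin{theorem}\label{th:criterion}
Let $q$ be finite-gap and let $\ell$ be the length of its longest gap. For all but finitely many $L>0$, the torus $\ct$ is stable if and only if
\begin{equation}\label{criterion}
\Delta(\lambda+jk)=\Delta(\lambda),\quad \lambda\in\bc,\ j\in\bz\setminus\{0\}\qquad\Longrightarrow\qquad\Delta(\lambda)\in[-2,2].
\end{equation}
It is stable for all sufficiently small $L$ and unstable for all $L>2\pi/\ell$.
\end{theorem}

We deduce Theorem~\ref{th:criterion} from a more precise statement on the spectral curve $\Gamma$ of $H$. This is a compact hyperelliptic curve of genus $g$. A point $P$ of $\Gamma^\circ=\Gamma\setminus\{\infty\}$ labels a Bloch solution with eigenvalue $\lambda(P)$ and multiplier $w(P)=e^{ip(P)}$.

\begin{definition}
A \emph{resonance} is a pair $P,P'\in\Gamma^\circ$ with
\[
w(P)=w(P'),\qquad \lambda(P)-\lambda(P')\in k\bz\setminus\{0\}.
\]
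It is \emph{hyperbolic} if $|w(P)|\neq1$. If $|w(P)|=1$, it is \emph{elliptic} when the group velocities $d\lambda/dp$ at $P$ and $P'$ differ, and \emph{parabolic} when they agree.
\end{definition}

Condition \eqref{criterion} says that there is no hyperbolic resonance.

\begin{theorem}\label{th:main}
Let $q$ be finite-gap.

(i) If every resonance is elliptic, then there are $\varepsilon_0,C>0$ such that every smooth solution of \eqref{KP} with $\dist(u(0),\ct)<\varepsilon_0$ satisfies
\[
\dist(u(t),\ct)\leq C\dist(u(0),\ct)^{1/2}
\]
throughout its interval of existence.

(ii) If there is a hyperbolic resonance, then \eqref{KP} has a smooth global solution which depends on $y$ at every time and approaches $\ct$ in every $C^m$ norm as $t\to\pm\infty$. In particular $\ct$ is unstable.
\end{theorem}

Instability for long periods does not require finitely many gaps.

\begin{theorem}\label{th:infinite}
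Let $q$ be any non-constant real smooth $1$-periodic potential with zero mean, and let $\ell$ be the length of its longest gap. If $L>2\pi/\ell$, the conclusion of Theorem~\ref{th:main}(ii) holds.
\end{theorem}

\begin{remark}
Two cases are left undecided. The first consists of the finitely many periods with a parabolic resonance and no hyperbolic one. The second is that of infinitely many gaps and $L\leq2\pi/\ell$. The estimate in Theorem~\ref{th:main}(i) passes to limits of smooth solutions in $\ce$; see \cite{IK} for the Cauchy problem.
\end{remark}

In place of the higher integrals we use Bloch eigenvalues of the two-dimensional Lax operator. Their second variation along $\ct$ continues to one half of $\Gamma$, with singularities at the resonances on its boundary. The residues there are indefinite. However, they are the divergence of a flow directed by the group velocity, and so they cannot cancel.

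Resonant points and perturbation series for Bloch functions of the KP Lax operator were studied by Krichever \cite{Kri}. Killip and Vi\c{s}an \cite{KV} used conserved spectral quantities, rather than polynomial integrals, to prove stability of KdV multisolitons. The solutions in part (ii) are periodic analogues of those in \cite{Zak}. The association of homoclinic orbits with complex double points appears for the sine-Gordon equation in \cite{EFM}.

Section~\ref{sec:gap} collects the facts about Hill operators that we need. Section~\ref{sec:eig} constructs the conserved eigenvalues and computes their variations. The two parts of Theorem~\ref{th:main} are proved in Sections~\ref{sec:stable} and~\ref{sec:unstable}, and the latter ends with the proof of Theorem~\ref{th:criterion}. Section~\ref{sec:infinite} treats infinitely many gaps.

\section{Finite-gap potentials}\label{sec:gap}

\subsection{Spectral curve}

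Let the spectrum of $H$ on the line be $\sigma=[E_0,E_1]\cup\dots\cup[E_{2g},\infty)$ and put $\Pi(\lambda)=\prod_i(\lambda-E_i)$. Then $\Gamma$ is the Riemann surface of $\sqrt\Pi$, and we denote its involution by $\iota$. We use the following classical facts \cite{BBEIM,MvM,MO}.

\begin{itemize}
\item[(a)] Locally on $\Gamma^\circ$ there are nonzero solutions $\psi_P$ of $H\psi=\lambda(P)\psi$, holomorphic in $P$, with $\psi_P(x+1)=w(P)\psi_P(x)$. The multiplier $w=e^{ip}$ is holomorphic on $\Gamma^\circ$, and
\[
w\circ\iota=w^{-1},\qquad w+w^{-1}=\Delta(\lambda),\qquad dp=\frac{D(\lambda)\,d\lambda}{2\sqrt{\Pi(\lambda)}}.
\]
Here $D$ is monic of degree $g$, with one zero inside each open gap. The \emph{real locus} $\{|w|=1\}$ is the preimage of $\sigma$, and $p$ is a local coordinate at each of its points. The function $\lambda$ identifies $\Gamma_+=\{|w|<1\}$ with $\bc\setminus\sigma$. Away from branch points, $\psi_P$ and $\psi_P^*:=\psi_{\iota P}$ are independent.

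\item[(b)] For fixed $x$, the zeros of $P\mapsto\psi_P(x)$ form a non-special divisor of degree $g$. Up to a nowhere vanishing holomorphic factor independent of $x$, the product $\psi_P\psi_P^*$ is a monic polynomial $F(x,\lambda)$ of degree $g$ in $\lambda$. It satisfies $\int_0^1F\,dx=D$ and
\begin{equation}\label{GD}
F(x,\lambda)\sqrt{\lambda/\Pi(\lambda)}=1+\frac{q}{2\lambda}+\frac{3q^2-q''}{8\lambda^2}+O(\lambda^{-3}).
\end{equation}

\item[(c)] Near $\infty$ one can take $1/p$ as a local coordinate. Then $\lambda-p^2$ is a real power series in $p^{-2}$ without constant term. One can normalise $\psi_P$ so that $e^{-ipx}\psi_P$ is a holomorphic function of $1/p$ with values in $C^1(\br/\bz)$, equal to $1$ at $\infty$.

\item[(d)] A branch of $p$ maps the upper half of the $\lambda$-plane conformally onto the first quadrant with $g$ vertical slits removed. The interval $(-\infty,E_0)$ goes to the imaginary axis. Each gap goes up the left bank of a slit and down its right bank.

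\item[(e)] If $q$ evolves by KdV and $\psi_P$ by $\psi_t=(-4\partial_x^3+6q\partial_x+3q_x)\psi$, then
\[
t^{-1}\log\|\psi_P(t)\|_{L^2(0,1)}\longrightarrow-\im\Omega(P)\qquad(t\to\pm\infty).
\]
Here $d\Omega=N(\lambda)d\lambda/(2\sqrt\Pi)$ for a real polynomial $N=12\lambda^{g+1}+\cdots$. Its integral across each gap is zero, and $\im\Omega=0$ over $\sigma$.
\end{itemize}

The objects $\Gamma$, $w$, $D$ and $\Omega$, and the value of $E$, are the same for all potentials in $\ct$.

\subsection{Isospectral torus}

Let $\mu_n$ be the Dirichlet eigenvalues of $H$ on $[0,1]$, and let $\kappa_n=\log|f_n'(1)/f_n'(0)|$ for the corresponding eigenfunctions $f_n$. The map $q\mapsto(\mu_n,\kappa_n)_{n\geq1}$ is an analytic coordinate system on $L^2(0,1)$ \cite{PT}. The pair $(\mu_n,\kappa_n)$ lies on the component of
\begin{equation}\label{oval}
(-1)^n\Delta(\mu)=2\cosh\kappa
\end{equation}
above the $n$th gap. This component is a smooth oval for an open gap and a point for a closed gap. The torus $\ct$ is a smooth compact submanifold of $\ce$, and these coordinates identify it with the product of the $g$ ovals \cite{MvM,PT}.

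\begin{lemma}\label{tangent}
Let $h\in L^2(0,1)$ be real. Suppose that the derivative of $\Delta$ in the direction $h$ vanishes identically, and that $h$ is orthogonal to all products of two solutions of $Hf=\lambda f$ at every closed gap $\lambda$. Then $h\in T_q\ct$.
\end{lemma}

\begin{proof}
At a closed gap, variation of constants shows that the derivative of the monodromy matrix in the direction $h$ is zero. Hence so is the derivative of $(\mu_n,\kappa_n)$. At an open gap, \eqref{oval} shows that the derivative of $(\mu_n,\kappa_n)$ is tangent to the oval. Thus $h$ has the same coordinates as a vector tangent to $\ct$.
\end{proof}

\subsection{Resolvent}

For $w\in\bc^*$ let $H_w$ be the operator $H$ acting on functions with $f(x+1)=wf(x)$. Its eigenvalues, with algebraic multiplicities, are the roots of $\Delta(\lambda)=w+w^{-1}$. Write $[a]$ for the distance from $a\in\bc$ to $2\pi\bz$.

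\begin{lemma}\label{resolvent}
Let $Q\in\Gamma^\circ$ be close to $\infty$, let $\tilde p=p(Q)$, and let $w=e^{ip}$ with $\tilde p\pm p\notin2\pi\bz$. Then for periodic $f$,
\[
\sup_x\big|e^{-ipx}(H_w-\lambda(Q))^{-1}(e^{ipx}f)\big|\leq\frac{C}{|\tilde p|}\Big(1+\frac1{[\tilde p-p]}+\frac1{[\tilde p+p]}\Big)\|f\|_{L^1},
\]
where $C$ is independent of $Q$ and $p$.
\end{lemma}

\begin{proof}
The resolvent is given by integration over $x-1\leq x'\leq x$ against the kernel
\[
\frac1{W}\left(\frac{\psi_Q(x)\psi_Q^*(x')}{1-e^{i(\tilde p-p)}}-\frac{\psi_Q^*(x)\psi_Q(x')}{1-e^{-i(\tilde p+p)}}\right),\qquad W=\psi_Q\,\partial_x\psi_Q^*-\psi_Q^*\,\partial_x\psi_Q .
\]
By (c) we have $W\sim-2i\tilde p$, and the periodic factors of $\psi_Q$ and $\psi_Q^*$ are bounded. Now apply the bound $|e^{iar}/(1-e^{ia})|\leq C(1+1/[a])$, valid for $0\leq r\leq1$, with $r=x-x'$ and $a=\pm\tilde p-p$.
\end{proof}

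\subsection{Resonances}

Define the \emph{velocity} $c:\Gamma^\circ\to\br$ by $c=\im\lambda/\im p$ off the real locus and by $c=d\lambda/dp$ on it. It is continuous, since near the real locus $\lambda$ is a holomorphic function of $p$ which is real for real $p$. By (c),
\begin{equation}\label{velocity}
c=2\re p+o(1)\qquad(P\to\infty).
\end{equation}
A resonance is elliptic exactly when $c(P)\neq c(P')$.

\begin{lemma}\label{periods}
For all sufficiently large $k$ every resonance is elliptic. For $k<\ell$ there is a hyperbolic resonance. Only finitely many $k\geq\ell$ have a parabolic resonance.
\end{lemma}

\begin{proof}
We claim that the pairs $P\neq P'$ with equal $w$ and equal $c$ lie in a compact subset of $\Gamma^\circ\times\Gamma^\circ$. Suppose that $P\to\infty$ along such pairs. Then $|c|+|\im p|\to\infty$, so $P'\to\infty$ too. Now $p-p'\in2\pi\bz$, and $p-p'=o(1)$ by \eqref{velocity}, which forces $P=P'$. The claim follows. It bounds $\lambda(P)-\lambda(P')$ and gives the first assertion.

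Take a gap of length $\ell$. Points at equal height on the two banks of its slit have equal multipliers, and the difference of their eigenvalues takes every value in $(0,\ell)$. This gives the second assertion.

The pairs $P\neq P'$ on the real locus with equal $w$ form a closed real-analytic curve in $\Gamma^\circ\times\Gamma^\circ$, with local coordinate $p$. On this curve $\lambda(P)-\lambda(P')$ has derivative $c(P)-c(P')$. Its critical set is compact by the claim, so it has finitely many critical values. A parabolic resonance requires one of them to be a nonzero multiple of $k$.
\end{proof}

\section{Conserved eigenvalues}\label{sec:eig}

In this section and the next we assume that every resonance is elliptic.

\subsection{Lax operator}

Equation \eqref{KP} is equivalent to $\partial_t\cl=[B,\cl]$, where
\begin{equation}\label{lax}
\cl=-i\partial_y-\partial_x^2+u,\qquad B=-4\partial_x^3+6u\partial_x+3u_x-3i\,\partial_x^{-1}u_y .
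\end{equation}
By the Hausdorff--Young and H\"older inequalities, a Fourier multiplier on the torus whose symbol is summable to the fourth power is compact from $L^2$ to $L^4$. Since $\sum_{n\neq0}\sum_j(n^2+j^2/n^2)^{-2}<\infty$, the embedding $\ce\subset L^4$ is compact.

\begin{lemma}\label{conserved}
Fix $\lambda<E_0$, regarded as a point of $\Gamma_+$. Let $\cl$ act on functions which are $L$-periodic in $y$ and have multiplier $w(\lambda)$ in $x$. For $u$ in an $L^4$-neighbourhood of $\ct$, it has a simple eigenvalue $\omega(\lambda;u)$, analytic in $u$ and equal to $\lambda$ on $\ct$. This eigenvalue is constant along smooth solutions of \eqref{KP} while they stay in that neighbourhood.
\end{lemma}

\begin{proof}
Write $w=e^{-\gamma}$ with $\gamma>0$. After conjugation by $e^{-\gamma x}$, the operator with $u=0$ has symbol $jk+(2\pi n+i\gamma)^2$. One plus its modulus is comparable to $1+|jk+4\pi^2n^2|+|n|$, and the inverse of this is summable to the fourth power. Hence the resolvent is compact from $L^2$ to $L^4$, and multiplication by $u\in L^4$ is a relatively compact perturbation.

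For $u\in\ct$ the operator is $\bigoplus_j(H_w+jk)$. The eigenvalue $\lambda$ occurs only for $j=0$, because there is no hyperbolic resonance. It is algebraically simple, because $\Delta'(\lambda)\neq0$. Analytic perturbation theory \cite{Kato} and compactness of $\ct$ give $\omega(\lambda;u)$.

The symbol grows at least like $|n|+|j|^{1/2}$. So for smooth $u$ the eigenfunction $\psi$ is smooth, as is the eigenfunction $\psi^\dagger$ of the transposed operator. Along a smooth solution we obtain $\dot\omega\,\langle\psi^\dagger\psi\rangle=\langle\psi^\dagger[B,\cl]\psi\rangle=0$, and $\langle\psi^\dagger\psi\rangle\neq0$ by simplicity.
\end{proof}

\subsection{Variational formulae}

Let $q\in\ct$ and $v=\sum_jv_j(x)e^{ijky}\in\ce$. Then $v_{-j}=\bar v_j$ and each $v_j$ has zero mean. We expand
\[
\omega(\lambda;q+\varepsilon v)=\lambda+\varepsilon\,\omega_1[q,v](\lambda)+\varepsilon^2\omega_2[q,v](\lambda)+O(\varepsilon^3).
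\]
By (b), the first variation is
\begin{equation}\label{first}
\omega_1[q,v]=\frac{\int_0^1v_0\psi\psi^*dx}{\int_0^1\psi\psi^*dx}=\frac{\int_0^1v_0F\,dx}{D(\lambda)}.
\end{equation}
It belongs to the space $\cv=\{A/D: A\in\bc[\lambda],\ \deg A<g\}$, which is finite-dimensional and independent of $q\in\ct$. Since $dE_q(v)=\int_0^1(3q^2-q'')v_0\,dx$, the expansion \eqref{GD} gives a linear functional $e$ on $\cv$, independent of $q$, with
\begin{equation}\label{dE}
dE_q(v)=e\big(\omega_1[q,v]\big).
\end{equation}

The Rayleigh--Schr\"odinger formula gives $\omega_2[q,v]=\sum_js_j$, where
\begin{equation}\label{second}
s_j(P)=-\frac{\int_0^1\psi_P^*\,v_{-j}\,R_j(P)(v_j\psi_P)\,dx}{\int_0^1\psi_P\psi_P^*\,dx},\qquad R_j(P)=\big(H_{w(P)}-\lambda(P)+jk\big)^{-1}.
\end{equation}
For $j=0$ the inverse means the reduced resolvent. Each $s_j$ is meromorphic on $\Gamma^\circ$. For $j\neq0$ this holds because $\Delta(\lambda-jk)\not\equiv\Delta(\lambda)$. For $j=0$ it follows by expanding the equation $\Delta(\omega;q+\varepsilon v_0)=w+w^{-1}$.

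The poles of the different $s_j$ may accumulate on the real locus, so we need a uniform estimate.

\begin{lemma}\label{uniform}
For each compact $K\subset\Gamma^\circ$ there are $C$ and $J$ such that
\[
|D(\lambda)s_j(P)|\leq \frac{C\|v_j\|_{L^2}^2}{\im p(P)}\qquad\text{for }P\in K\cap\Gamma_+,\ |j|\geq J.
\]
In particular $\omega_2[q,v]$ extends meromorphically to $\Gamma_+$.
\end{lemma}

\begin{proof}
Let $Q$ lie over $\lambda(P)-jk$ and put $\tilde p=p(Q)$. As $j\to+\infty$ we have $|\im\tilde p|\to\infty$. As $j\to-\infty$ we have $|c(Q)|\to\infty$, and
\[
|\im\tilde p|=\frac{|\im\lambda(P)|}{|c(Q)|}=\frac{|c(P)|}{|c(Q)|}\im p\leq\tfrac12\im p .
\]
Both statements are uniform on $K$. Hence $[\tilde p\pm p]\geq\frac12\im p$ for large $|j|$. Apply Lemma~\ref{resolvent} to the numerator of \eqref{second} and (b) to its denominator.
\end{proof}

\section{Stability}\label{sec:stable}

The main step is to show that the first two variations detect every direction transverse to $\ct$.

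\begin{proposition}\label{rigid}
Let $q\in\ct$ and $v\in\ce$. If $\omega_1[q,v]=0$ and $\omega_2[q,v]\in\cv$, then $v\in T_q\ct$.
\end{proposition}

\subsection{Residues on the real locus}

Fix $w_0=e^{ip_0}$ with $p_0$ real, and let $Z=w^{-1}(w_0)\subset\Gamma^\circ$. We use $p$, near $p_0$, as a local coordinate at every $P\in Z$. This gives holomorphic branches $\lambda_P(p)$ and $\psi_P(p)$. For real $p$ they are the eigenvalues and eigenfunctions of the self-adjoint operator $H_{e^{ip}}$, and we normalise them in $L^2(0,1)$. They are orthogonal. When two eigenvalues coincide, which happens only at a closed gap, orthogonality holds by continuity in $p$.

Call distinct points $P,P'\in Z$ \emph{linked} if $\lambda(P)-\lambda(P')=jk$ for some $j\in\bz$, and in that case put
\[
M(P,P')=\int_0^1v_j\,\psi_P\,\overline{\psi_{P'}}\,dx .
\]
Then $|M(P,P')|=|M(P',P)|$. Linked points have different velocities. For $j\neq0$ this is our assumption. For $j=0$ the points are $P$ and $\iota P$ over a closed gap, where $c(\iota P)=-c(P)\neq0$.

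\begin{lemma}\label{vanish}
If $\omega_2[q,v]\in\cv$, then $M(P,P')=0$ for all linked pairs.
\end{lemma}

\begin{proof}
Near $P\in Z$, the singular part of $s_j$ comes from the points $P'\neq P$ of $Z$ with $\lambda(P')=\lambda(P)-jk$. There are at most two of them. For real $p$ each contributes
\[
\frac{\big|\int_0^1v_j\psi_P(p)\overline{\psi_{P'}(p)}\,dx\big|^2}{\lambda_P(p)-\lambda_{P'}(p)-jk}.
\]
This has at most a simple pole at $p_0$, with residue
\[
I(P,P')=\frac{|M(P,P')|^2}{c(P)-c(P')}=-I(P',P).
\]
Elements of $\cv$ have no poles on the real locus. Multiply $\sum_js_j$ by $p-p_0$, set $p=p_0+i\tau$, and let $\tau\downarrow0$. Lemma~\ref{uniform} and dominated convergence give
\begin{equation}\label{balance}
\sum_{P'\text{ linked to }P}I(P,P')=0\qquad\text{for every }P\in Z .
\end{equation}

We claim that $\sum_{P,P'}|I(P,P')|<\infty$. All but finitely many points of $Z$ are the points $P_n$ near $\infty$ with $p=p_0+2\pi n$ and $|n|\geq n_0$, where $n_0$ is large. For a fixed $P$, the differences $|c(P)-c(P')|$ over linked $P'$ are bounded below, and $\sum_{P'}|M(P,P')|^2\leq C\sum_j\|v_j\|_{L^2}^2$. So it is enough to consider linked pairs $(P_n,P_{n-\nu})$. For these,
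\[
jk=\lambda(P_n)-\lambda(P_{n-\nu})=2\pi\nu\big(2p_0+2\pi(2n-\nu)\big)+o(1)\qquad(n_0\to\infty),
\]
so $j$ and $\nu$ determine $n$. By \eqref{velocity}, the velocities differ by at least $|\nu|$. By (c), $\psi_{P_n}\overline{\psi_{P_{n-\nu}}}$ is $e^{2\pi i\nu x}$ times a periodic function bounded in $C^1$. Integration by parts gives $|M|\leq C\|v_j\|_{H^1}/|\nu|$. The claim follows from $\sum_j\|v_j\|_{H^1}^2\leq C\|v\|^2$.

Now fix $b\in\br$ and sum \eqref{balance} over all $P$ with $c(P)>b$. The terms with $c(P')>b$ cancel in pairs, leaving
\[
\sum_{c(P)>b\geq c(P')}\frac{|M(P,P')|^2}{c(P)-c(P')}=0 .
\]
Every term is non-negative, so every term vanishes. Each linked pair occurs for some $b$.
\end{proof}

\subsection{Completeness}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Fix $j\neq0$ and put $\phi_P=R_j(P)(v_j\psi_P)$. This is meromorphic in $P$, with poles only at resonances. These are elliptic, so the poles are at most simple, with residues
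\[
\sum_{P'}\frac{M(P,P')\psi_{P'}}{c(P')-c(P)}.
\]
The residues vanish by Lemma~\ref{vanish}. Thus, for fixed $x$, the function
\[
f(x,P)=\phi_P(x)/\psi_P(x),
\]
which does not depend on the normalisation of $\psi_P$, is meromorphic on $\Gamma^\circ$. Its poles are bounded by the non-special divisor in (b).

Consider the circles $|p|=\pi(m+\frac12)$ around $\infty$, for large integers $m$. There is a point over $\lambda(P)-jk$ with $\tilde p=p-jk/(2p)+O(p^{-3})$. On these circles $[\tilde p-p]^{-1}=O(|p|)$ and $[\tilde p+p]\geq1$. Lemma~\ref{resolvent} and (c) show that $f$ is bounded on them, uniformly in $m$. By the maximum principle $f$ is regular at $\infty$. By the Riemann--Roch theorem it is therefore independent of $P$.

Substituting $\phi_P=f(x)\psi_P$ in $(H-\lambda+jk)\phi_P=v_j\psi_P$ gives
\[
(jkf-f''-v_j)\,\psi_P=2f'\,\partial_x\psi_P
\]
for all $P$. Apply this to $P$ and $\iota P$ away from the branch points. We find $f'=0$ and $v_j=jkf$. Since $v_j$ has zero mean, it vanishes.

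It remains to consider $v=v_0$. The derivative of $\Delta$ in this direction is $-\Delta'(\lambda)\,\omega_1[q,v]=0$. At a closed gap the solutions are spanned by $\psi_P$ and $\overline{\psi_P}$. We have $\int v_0|\psi_P|^2=0$ by \eqref{first}, and $\int v_0\psi_P^2=0$ by Lemma~\ref{vanish}. Lemma~\ref{tangent} gives $v\in T_q\ct$.
\end{proof}

\subsection{Lyapunov function}

Choose distinct numbers $\lambda_1,\lambda_2,\dots<E_0$ converging to $E_0-1$, and put
\[
\Lambda_m(u)=|E(u)-E(\ct)|+\sum_{l=1}^m|\omega(\lambda_l;u)-\lambda_l| .
\]
In a neighbourhood of $\ct$ in $\ce$, this function is Lipschitz and conserved, and it vanishes on $\ct$.

\begin{proposition}\label{coercive}
For some $m$, the inequality $\dist(u,\ct)^2\leq m\Lambda_m(u)$ holds in a neighbourhood of $\ct$ in $\ce$.
\end{proposition}

\begin{proof}
Otherwise there are $u_m$ with $\varepsilon_m=\dist(u_m,\ct)\to0$ and $\Lambda_m(u_m)<\varepsilon_m^2/m$. Let $q_m\in\ct$ be a nearest point and write $u_m=q_m+\varepsilon_mv^m$. Then $\|v^m\|=1$ and $v^m\perp T_{q_m}\ct$. Passing to a subsequence, $q_m\to q$, and $v^m\to v$ weakly in $\ce$ and strongly in $L^4$. The limit satisfies $v\perp T_q\ct$.

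Put $a_m=\varepsilon_m^{-1}\omega_1[q_m,v^m]\in\cv$. For each fixed $l$ the function $\omega(\lambda_l;\cdot)$ is analytic in the $L^4$ topology, so Taylor's formula gives
\[
a_m(\lambda_l)+\omega_2[q,v](\lambda_l)\longrightarrow0 .
\]
Evaluation at $\lambda_1,\dots,\lambda_g$ is an isomorphism $\cv\to\bc^g$. Hence $a_m$ converges to some $a\in\cv$, and $\omega_1[q,v]=\lim\varepsilon_ma_m=0$. Moreover $\omega_2[q,v]=-a$ at every $\lambda_l$, and therefore on all of $\Gamma_+$.

Proposition~\ref{rigid} gives $v\in T_q\ct$. Thus $v=0$, and then $a=0$. By \eqref{dE},
\[
\frac{E(u_m)-E(q_m)}{\varepsilon_m^2}=e(a_m)+\tfrac12+3\langle q_m(v^m)^2\rangle+\varepsilon_m\langle(v^m)^3\rangle\longrightarrow\tfrac12 .
\]
This contradicts $\Lambda_m(u_m)<\varepsilon_m^2/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
Take $m$ as in Proposition~\ref{coercive}. While $u(t)$ remains in a fixed small neighbourhood of $\ct$,
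\[
\dist(u(t),\ct)^2\leq m\Lambda_m(u(t))=m\Lambda_m(u(0))\leq C\dist(u(0),\ct).
\]
If $\dist(u(0),\ct)$ is small enough, continuity in $t$ shows that the solution never leaves that neighbourhood.
\end{proof}

\section{Instability}\label{sec:unstable}

\subsection{Homoclinic solutions}

We use the binary Darboux transformation \cite{MS} in the following form. Let $q$ solve KdV. Let $\varphi$ solve $\cl\varphi=0$ and $\varphi_t=B\varphi$, with $u=q$ in \eqref{lax}, and suppose that it decays exponentially with its derivatives as $x\to+\infty$. If $\Theta=\int_x^\infty|\varphi|^2dx'$ is positive, then
\begin{equation}\label{darboux}
u=q-2\partial_x^2\log\Theta
\end{equation}
solves $(u_t-6uu_x+u_{xxx})_x=3u_{yy}$.

The next proposition holds for any number of gaps. It uses the fact that $\ct$ is compact in $C^\infty$.

\begin{proposition}\label{homoclinic}
Let $q(t)\in\ct$ solve KdV. Let $\psi_1,\psi_2$ be Bloch solutions evolving as in (e), with a common multiplier $w$, $|w|<1$, and with $\lambda_1-\lambda_2=jk$ for an integer $j\neq0$. Suppose that $\|\psi_1\|_{L^2(0,1)}/\|\psi_2\|_{L^2(0,1)}$ tends to $0$ in one direction of time and to $\infty$ in the other. Then the conclusion of Theorem~\ref{th:main}(ii) holds.
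\end{proposition}

\begin{proof}
Take $\varphi=e^{-i\lambda_1y}\psi_1+e^{-i\lambda_2y}\psi_2$. Then
\[
\Theta=e^{2y\im\lambda_1}\big(a+be^{-ijky}+\bar be^{ijky}\big),\qquad a=\int_x^\infty(|\psi_1|^2+|\psi_2|^2)\,dx',\quad b=\int_x^\infty\psi_1\bar\psi_2\,dx'.
\]
This is positive because $\psi_1$ and $\psi_2$ are independent. It is multiplied by $|w|^2$ under $x\mapsto x+1$. So \eqref{darboux} is smooth, real and doubly periodic, with zero mean in $x$, and it solves \eqref{KP}.

Suppose that $u$ is independent of $y$ at some time. Then $\partial_y\log\Theta$ is periodic and affine in $x$, so it is independent of $x$. It follows that $b/a$ is a constant $\beta$. Differentiating gives $\psi_1\bar\psi_2=\beta(|\psi_1|^2+|\psi_2|^2)$. Hence $\psi_1/\psi_2$ takes at most two values where it is defined, which contradicts $\lambda_1\neq\lambda_2$.

Let $t\to\pm\infty$, and let $\chi$ be the dominant one of $\psi_1,\psi_2$, normalised in $L^2(0,1)$. On $[0,1]$ the normalised Bloch solutions are bounded in every $C^m$, uniformly in $t$, and $\theta=\int_x^\infty|\chi|^2dx'\geq|w|^2$. Hence $u-\tilde q\to0$ in every $C^m$, where $\tilde q=q-2\partial_x^2\log\theta$.

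It remains to check that $\tilde q\in\ct$. For a bounded Bloch solution of $Hf=zf$, direct differentiation shows that
\[
\tilde f=f-\frac{\chi}{\theta}\int_x^\infty\bar\chi f\,dx'
\]
satisfies $-\tilde f''+\tilde q\tilde f=z\tilde f$. It has the same multiplier as $f$, and it is nonzero because $f$ is not a multiple of $\chi$. So $q$ and $\tilde q$ have the same discriminant on $\sigma$, and hence everywhere.

Starting the solution at a large negative time shows that $\ct$ is unstable.
\end{proof}

\subsection{Growth rates}

We regard $\gamma=\im p$ and $\delta=\im\Omega$ as functions on $\Gamma_+=\bc\setminus\sigma$. Both are invariant under complex conjugation. The count of zeros in the following proof is familiar from Whitham theory \cite{Lev}.

\begin{lemma}\label{rates}
If $\lambda_1\neq\lambda_2$ lie in $\{\im\lambda\geq0\}\setminus\sigma$ and $\gamma(\lambda_1)=\gamma(\lambda_2)$, then $\delta(\lambda_1)\neq\delta(\lambda_2)$.
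\end{lemma}

\begin{proof}
Put $\rho=d\Omega/dp=N/D$. For real $b$, the differential $d\Omega-b\,dp$ has zero integral across each gap. So the real polynomial $N-bD$, of degree $g+1$, has a zero in each of the $g$ gaps. All its zeros are therefore real. Since $\rho\sim12\lambda$, it follows that $\im\rho>0$ in the upper half-plane. The partial fraction expansion then gives $\rho'\geq12$ on the real axis away from the poles.

By (d), the level set $\gamma=\tau$ is a horizontal ray in the $p$-plane, interrupted by slits. Along each of its segments $d\delta=\im\rho\,dp$, so $\delta$ increases strictly from left to right. We show that it also increases across a slit of height $h>\tau$.

Let $\lambda_-(s)<\lambda_+(s)$ be the points of the gap at height $s$. Put
\[
\ell(s)=\lambda_+(s)-\lambda_-(s),\qquad r(s)=\rho(\lambda_-(s))-\rho(\lambda_+(s)).
\]
The function $\ell(s)$ is strictly decreasing, and $r(s)-r(s')\geq12(\ell(s')-\ell(s))$ for $s>s'$. The jump of $\delta$ across the slit is $\int_\tau^hr\,ds$, while $\int_0^hr\,ds=0$ by (e). Therefore
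\begin{equation}\label{jump}
\delta(\lambda_+(\tau))-\delta(\lambda_-(\tau))=\frac1h\int_\tau^h\!\!\int_0^\tau\big(r(s)-r(s')\big)ds'\,ds\geq\frac{12}h\int_\tau^h\!\!\int_0^\tau\big(\ell(s')-\ell(s)\big)ds'\,ds>0 .
\end{equation}
Thus $\delta$ is injective on the level set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
After applying $\iota$ if necessary, the hyperbolic resonance lies in $\Gamma_+$. Its two eigenvalues have the same imaginary part and the same value of $\gamma$. By Lemma~\ref{rates} and conjugation symmetry they have different values of $\delta$. By (e), Proposition~\ref{homoclinic} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
By Lemma~\ref{periods}, for all but finitely many $L$ either there is a hyperbolic resonance or every resonance is elliptic. The first case holds for $L>2\pi/\ell$ and the second for small $L$. Now apply Theorem~\ref{th:main}.
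\end{proof}

\section{Potentials with infinitely many gaps}\label{sec:infinite}

The lower bound in \eqref{jump} involves only one gap, so it survives finite-gap approximation. We use the Birkhoff coordinates $(z_n)_{n\geq1}$ of \cite{KaP}. For each integer $s\geq0$ they identify the potentials in $H^s$ with zero mean homeomorphically with a weighted sequence space. The isospectral tori are the sets on which all $|z_n|$ are fixed. The $n$th gap is closed exactly when $z_n=0$. The KdV flow rotates each $z_n$, and so it preserves the Haar probability measure on $\ct$.

\begin{proof}[Proof of Theorem~\ref{th:infinite}]
Since $k<\ell$, the longest gap contains points $\lambda_-<\lambda_+$ with equal multipliers and $\lambda_+-\lambda_-=k$. Let $\tau$ be their common value of $\gamma$. For a potential $q$ and a real $\lambda$ outside its spectrum, let $\chi$ be the Bloch solution decaying at $+\infty$, normalised in $L^2(0,1)$. Put
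\[
G(q,\lambda)=\re\int_0^1\bar\chi\,(-4\partial_x^3+6q\partial_x+3q_x)\chi\,dx .
\]
This is continuous in $(q,\lambda)\in H^3\times\br$. Along the KdV flow it is the logarithmic derivative of the norm of the evolving Bloch solution. By (e), its average over a finite-gap torus is $-\delta(\lambda)$.

Setting $z_n=0$ for $n>m$ maps $\ct$ onto a finite-gap torus $\ct_m$ and preserves Haar measure. These maps converge to the identity in $H^3$, uniformly on $\ct$. The discriminants therefore converge locally uniformly. For the chosen gap, so do the height $h$, the widths $\ell(s)$ and the points $\lambda_\pm(\tau)$. Applying \eqref{jump} to $\ct_m$ and passing to the limit gives
\[
\int_\ct\big(G(q,\lambda_-)-G(q,\lambda_+)\big)\,dq>0 .
\]
By Birkhoff's ergodic theorem, there is a KdV orbit in $\ct$ along which the integrand has the same positive time average in both directions of time. For that orbit the ratio of the norms of the two Bloch solutions tends to $\infty$ as $t\to+\infty$ and to $0$ as $t\to-\infty$. Proposition~\ref{homoclinic} completes the proof.
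\end{proof}

\end{document}
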